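\documentclass[a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage[english]{babel}
\usepackage{enumerate}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\khat}{\mathcal{H}}
\newcommand{\Fl}{\mathcal{F}\ell}
\newcommand{\an}{\textup{an}}
\newcommand{\HT}{\textup{HT}}
\newcommand{\too}{\longrightarrow}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\Max}{Max}
\DeclareMathOperator{\Spa}{Spa}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\ev}{ev}
\DeclareMathOperator{\inte}{int}
\DeclareMathOperator{\hotimes}{\hat\otimes}

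\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{The Levi problem for non-archimedean analytic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $k$ be a complete non-archimedean field and $X$ a separated $k$-analytic space in the sense of Berkovich, countable at infinity. We prove that $X$ is Stein if and only if it is locally Stein (for instance, good) and carries a strictly plurisubharmonic exhaustion function. This is the analogue of the theorem of Grauert and Narasimhan. The space may be singular and may have a boundary. For compact spaces the theorem implies that a good, holomorphically separable space has no higher coherent cohomology. It also implies that, for a compact morphism, being Stein is local on the target.

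When $X$ has no boundary and $k$ is non-trivially valued, we show that strict plurisubharmonicity outside a compact subset implies holomorphic convexity. The main gluing argument applies to perfectoid spaces as well: the preimage of every open affinoid under the Hodge--Tate period map of a Siegel variety is affinoid perfectoid.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}
A complex analytic space is Stein if and only if it carries a strictly plurisubharmonic exhaustion function. This solution of the Levi problem is due to Oka \cite{Oka} for domains over $\C^n$, to Grauert \cite{Grauert} for manifolds and to Narasimhan \cite{Narasimhan} in general. Its hypothesis is checked chart by chart and mentions no global holomorphic function. The aim of this paper is to prove such a theorem for Berkovich spaces.

Let $k$ be a complete non-archimedean field, whose valuation may be trivial. \emph{All $k$-analytic spaces are assumed separated.} For a function $f$ and a compact set $K$ we write $\|f\|_K = \sup_K |f|$, which is $0$ if $K$ is empty. Building on work of Kiehl \cite{KiehlAB} and Liu \cite{Liu}, Maculan and Poineau settled what a Stein space over $k$ should be.

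\begin{definition}[{\cite[\S 1]{MP}}] A $k$-analytic space $X$ is said to be:
\begin{itemize}
\item \emph{holomorphically separable} if the functions $|f|$, $f \in \Oc(X)$, separate its points;
\item \emph{holomorphically convex} if, for each compact $K \subset X$, the set of points $x$ such that $|f(x)| \le \|f\|_K$ for all $f \in \Oc(X)$ is compact;
\item a \emph{Liu space} if it is compact, holomorphically separable and $\Oc_X$ is \emph{universally acyclic}, that is, $\HH^q(X_{k'}, \Oc) = 0$ for all $q \ge 1$ and all complete valued extensions $k'$ of $k$;
\item \emph{Stein} if it has a G-cover by Liu domains $D_0 \subset D_1 \subset \cdots$ such that the maps $\Oc(D_{j+1}) \to \Oc(D_j)$ have dense image.
\end{itemize}
\end{definition}

Liu spaces are the compact Stein spaces. They include affinoid spaces.

\begin{theorem}[{\cite[Theorems 5.2 and 6.4]{MP}}] \label{Thm:MP} For a $k$-analytic space $X$ countable at infinity, the following are equivalent:
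\begin{enumerate}
\item $X$ is Stein;
\item for all complete valued extensions $k'$ of $k$, coherent sheaves on $X_{k'}$ are acyclic;
\item $X$ is holomorphically separable, holomorphically convex and $\Oc_X$ is universally acyclic.
\end{enumerate}
If $X$ has no boundary, the condition on $\Oc_X$ can be left out of \textup{(3)}, and the domains $D_j$ can be taken affinoid.
\end{theorem}

All these conditions are global, and the passage from local to global is known to be delicate. The analytic domain
\begin{equation} \label{eq:Bidisc}
\{ |z| = 1 \} \cup \{ |w| = 1\}
\end{equation}
of the closed unit bidisc is compact and holomorphically separable, and its inclusion in the bidisc is affinoid G-locally on the target. Yet its structure sheaf is not acyclic \cite[Example 9.1.2]{Berkeley}. Because of this example, the analogues of affine morphisms studied by Xia \cite{Xia} and Dine \cite{Dine} do not behave as they do for schemes. For compact curves there is a geometric criterion, due to Fresnel and Matignon \cite{FM}: an irreducible one is either affinoid or projective.

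Plurisubharmonic functions on Berkovich spaces have been studied by Chambert-Loir and Ducros \cite{CLD}, Gubler and Rabinoff \cite{GR}, and Wu \cite{Wu}. In particular Wu develops a theory of polynomial convexity and Runge domains, and proves analogues of Rossi's local maximum principle and of the Forn{\ae}ss--Narasimhan theorem. We are not aware of an earlier theorem deducing the Stein property of an abstract space from the existence of such functions.

\subsection{Statement of the results}
Throughout, $\inte B$ and $\partial B$ denote the \emph{topological} interior and boundary of a subset $B$ of the ambient space. A $k$-analytic space is \emph{locally Stein} if each point has a neighbourhood which is a Liu domain. Stein spaces are locally Stein. So are good spaces, in particular spaces without boundary.

\begin{definition} \label{def:psh} A function $\phi \colon X \to [-\infty, +\infty)$ is said to be:
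\begin{itemize}
\item \emph{Fubini--Study} if $\phi = \frac{1}{m}\max_{i} (\log |f_i| + c_i)$ for an integer $m \ge 1$ and finitely many $f_i \in \Oc(X)$ and $c_i \in \R$;
\item \emph{plurisubharmonic}, or \emph{psh}, if it is locally the limit of a decreasing net of Fubini--Study functions;
\item \emph{strictly psh at a point $x$} if there are a Liu neighbourhood $B$ of $x$ and continuous psh functions $\psi, \psi' \colon B \to \R$ such that $\phi = \psi + \psi'$ on $B$ and $\psi(x) < \psi(y)$ for all $y \in \partial B$;
\item an \emph{exhaustion} if $\{ \phi < c \}$ is relatively compact for all $c \in \R$.
\end{itemize}
\end{definition}

\begin{remark} The second notion is a variant of those of \cite{Wu} and \cite[\S 5.1]{FHX}. The third imitates the complex one, where $\psi(z) = \epsilon |z - x|^2$. The neighbourhood $B$ cannot be taken arbitrarily small, because a real-valued Fubini--Study function is constant near each rigid point. For instance $\log \max(1, |z_1|, \dots, |z_n|)$ is strictly psh on $\A^{n, \an}_k$.
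\end{remark}

The obstruction to being Stein is described by the maximum principle.

\begin{definition} Let $L$ and $K$ be compact subsets of a $k$-analytic space $X$.
\begin{itemize}
\item A \emph{peak} of $L$ is a pair $(B, f)$, where $B$ is a compact analytic domain of $X$ and $f \in \Oc(B)$, such that $\|f\|_{L \cap \partial B} < \|f\|_{L \cap B}$.
\item The \emph{local Shilov boundary} $\Gamma(L) \subset L$ is the set of points each neighbourhood of which contains the domain $B$ of a peak of $L$.
\item $L$ is a \emph{local maximum set} if $L \neq \emptyset$ and $\Gamma(L) = \emptyset$.
\item $K^\natural$ is the closure of the union of all compact subsets $L$ with $\Gamma(L) \subset K$.
\end{itemize}
\end{definition}

Note that $K \subset K^\natural$. A proper curve in $X$ is a local maximum set, but there are others (Example \ref{ex:Toroidal}). Our main result is:

\begin{theorem}[{\emph{cf.} Theorem \ref{Thm:Levi}}] \label{Thm:LeviIntro} Let $X$ be a locally Stein $k$-analytic space, countable at infinity. The following are equivalent:
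\begin{enumerate}
\item $X$ is Stein;
\item $X$ has a continuous exhaustion function which is strictly psh at every point;
\item psh functions separate the points of $X$ and, for each compact $K \subset X$, the set $\{ x \in X : \phi(x) \le \sup_K \phi \textup{ for all psh functions } \phi \textup{ on } X\}$ is relatively compact;
\item $X$ contains no local maximum set and $K^\natural$ is compact for each compact $K \subset X$.
\end{enumerate}
In particular, a compact $k$-analytic space is a Liu space if and only if it is locally Stein and contains no local maximum set.
\end{theorem}

Thus the cohomological hypothesis in Theorem \ref{Thm:MP} (3) amounts to a local condition, and the failure in \eqref{eq:Bidisc} is already visible on a germ.

\begin{corollary} \label{Cor:Good} A good $k$-analytic space, countable at infinity, is Stein if and only if it is holomorphically separable and holomorphically convex. In particular, coherent sheaves are acyclic on every good compact analytic domain of an affinoid space.
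\end{corollary}

\begin{proof} Condition (3) holds because $\log |f|$ is psh for $f \in \Oc(X)$. \end{proof}

\begin{corollary}[{\emph{cf.} \S \ref{sec:Morphisms}}] \label{Cor:Morphisms} Let $\pi \colon X \to Y$ be a morphism of $k$-analytic spaces with $Y$ Stein. Suppose that $\pi$ is topologically proper or, more generally, that $X$ has a psh exhaustion function. Then $X$ is Stein in each of the following cases:
\begin{enumerate}
\item $Y$ is covered by open subsets $V$ such that $\pi^{-1}(V)$ is Stein;
\item $X$ and $Y$ are good and the fibres of $\pi$ are holomorphically separable.
\end{enumerate}
\end{corollary}

Liu spaces cannot be avoided here: a locally trivial bundle with affinoid base and affinoid fibre is always a Liu space, but need not be affinoid (Example \ref{ex:NotAffinoid}).

For spaces without boundary we also obtain Grauert's theorem on strongly pseudoconvex spaces:

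\begin{theorem}[{\emph{cf.} Theorem \ref{Thm:OneConvex}}] \label{Thm:OneConvexIntro} Suppose $k$ non-trivially valued. Let $X$ be a $k$-analytic space without boundary, having a continuous psh exhaustion function which is strictly psh outside a compact subset. Then $X$ is holomorphically convex, and $\HH^q(X, F)$ is finite-dimensional for all coherent sheaves $F$ and all $q \ge 1$.
\end{theorem}

The heart of the proof uses no finiteness hypothesis, and yields a version of Corollary \ref{Cor:Morphisms} (1) for perfectoid spaces (Theorem \ref{Thm:Perfectoid}). Here is an application. Let $C$ be a complete algebraically closed extension of $\Q_p$, let $\mathcal{X}^\ast$ be the minimal compactification of a Siegel variety over $C$ with infinite level at $p$, and let $\pi_{\HT} \colon \mathcal{X}^\ast \to \Fl$ be the Hodge--Tate period map. Scholze \cite{ScholzeTorsion} proved that certain standard affinoids covering the flag variety $\Fl$ have affinoid perfectoid preimage.

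\begin{theorem}[{\emph{cf.} \S \ref{sec:HT}}] \label{Thm:HT} The preimage under $\pi_{\HT}$ of every open affinoid subspace of $\Fl$ is affinoid perfectoid.
\end{theorem}

The proof of Theorem \ref{Thm:LeviIntro} has two steps. The first builds $X$ from the empty set by attaching small caps one at a time (Proposition \ref{Prop:Decomposition}). This is modelled on Grauert's method of bumps \cite{Grauert}, with a compactness argument in place of partitions of unity. The idea that local maximum sets are the obstruction comes from complex analysis: see Rossi \cite{Rossi}, S{\l}odkowski and Tomassini \cite{ST} and, in terms of currents, Sibony \cite{Sibony}.

The second step shows that attaching a cap to a Liu space gives a Liu space (Proposition \ref{Prop:Cap}). At this point Grauert uses compact operators, which are not available when $X$ has a boundary. We use instead a gluing lemma with estimates, in the spirit of Oka's \cite{Oka}. It requires the two pieces to overlap along a collar $\rho \le |f| \le r$ with $\rho < r$. Open covers provide such collars, whereas G-covers do not.

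\subsubsection*{Structure of the paper} Section \ref{sec:Estimates} collects estimates on Liu spaces, and Section \ref{sec:Maximum} studies the local Shilov boundary. The two steps above are carried out in Section \ref{sec:Caps}. Theorem \ref{Thm:LeviIntro} and Corollary \ref{Cor:Morphisms} are proved in Section \ref{sec:Levi}, Theorem \ref{Thm:OneConvexIntro} in Section \ref{sec:OneConvex}, and Theorem \ref{Thm:HT} in Section \ref{sec:Perfectoid}. Appendix \ref{sec:Examples} contains the two examples.

\subsubsection*{Conventions} Analytic spaces are those of \cite{BerkovichIHES}, and cohomology is taken for the G-topology. Results of \cite{MP} are numbered as in its arXiv version. For a function $u$ on a set $Q$, we denote by $\Max_Q(u)$ the set of points of $Q$ where $u$ equals $\sup_Q u$.

\section{Estimates on Liu spaces} \label{sec:Estimates}

Let $Y$ be a compact $k$-analytic space. Choose a finite affinoid cover of $Y$ and, for $g \in \Oc(Y)$, let $\nu_Y(g)$ be the maximum of the Banach norms of the restrictions of $g$. This makes $\Oc(Y)$ a Banach algebra. By Tate's theorem \cite[Proposition 2.2.5]{Berkovich90}, the equivalence class of $\nu_Y$ does not depend on the cover. The following properties hold, the second by \cite[Proposition 2.1.4]{Berkovich90}:
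\begin{enumerate}[(N1)]
\item $\|g\|_Y \le \nu_Y(g)$, restriction maps are bounded and, if $Y$ is the union of compact analytic domains $Y'$ and $Y''$, then $\nu_Y$ is equivalent to $\max(\nu_{Y'}, \nu_{Y''})$;
\item if $s > 0$ and $\|g\|_Y \le s$, then the sequence $s^{-n} \nu_Y(g^n)$ is bounded.
\end{enumerate}

A bounded linear map $u$ of Banach spaces is \emph{admissible} if there is a constant $M$ such that each element $e$ of its image has a preimage of norm at most $M \|e\|$.

\begin{remark} \label{Rmk:OpenMapping} If $k$ is non-trivially valued, the open mapping theorem shows that $u$ is admissible when its image is closed, for instance of finite codimension. If $k$ is trivially valued, let $k' = k(\!(t)\!)$ with $|t| = 1/2$. For a Banach space $E$, the space $E \hotimes_k k'$ consists of Laurent series $\sum e_n t^n$, with norm $\max 2^{-n}\|e_n\|$. Taking constant terms shows that $u$ is admissible as soon as $u \hotimes_k k'$ is. Recall also that $\Oc(Y) \hotimes_k k' = \Oc(Y_{k'})$ \cite[Theorem A.5]{MP}.
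\end{remark}

\begin{lemma} \label{lem:Cousin} Let $Y$ be a compact $k$-analytic space, the union of compact analytic domains $Y'$ and $Y''$. Suppose that $\Oc_Y$ is universally acyclic, or that $k$ is non-trivially valued and $\HH^1(Y, \Oc)$ is finite-dimensional. Then the difference map
$$ \Oc(Y') \oplus \Oc(Y'') \too \Oc(Y' \cap Y''), \qquad (u, v) \longmapsto u - v, $$
is admissible.
\end{lemma}

\begin{proof} By the Mayer--Vietoris sequence its cokernel embeds in $\HH^1(Y, \Oc)$, and likewise after extending scalars. Apply Remark \ref{Rmk:OpenMapping}. \end{proof}

The next lemma is a quantitative form of a special case of \cite[Proposition 3.9]{MP}.

\begin{lemma} \label{lem:Weierstrass} Let $B$ be a compact $k$-analytic space with $\Oc_B$ universally acyclic. Let $f \in \Oc(B)$, $r > 0$ and $B_r = \{ |f| \le r \}$. Then $\Oc_{B_r}$ is universally acyclic and
$$ \ev \colon \Oc(B)\{ r^{-1} T\} \too \Oc(B_r), \qquad T \longmapsto f, $$
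is an admissible surjection. In particular $\Oc(B)$ is dense in $\Oc(B_r)$.
\end{lemma}

\begin{proof} Let $A$ be the algebra of an affinoid domain of $B$. Multiplication by $T - f$ on $A\{r^{-1}T\}$ is injective. Indeed, if it kills $\sum a_n T^n$, then $f a_0 = 0$ and $a_{n-1} = f a_n$, so each $a_n$ is killed by a power of $f$. As $A$ is noetherian, a single power $f^e$ kills them all, and $a_n = f^e a_{n+e} = 0$.

Let $\mathrm{C}^\bullet$ be the \v{C}ech complex of a finite affinoid cover of $B$, and $\mathrm{C}_r^\bullet$ that of the induced cover of $B_r$. We obtain an exact sequence
$$ 0 \too \mathrm{C}^\bullet\{r^{-1}T\} \xrightarrow{\ T - f\ } \mathrm{C}^\bullet\{r^{-1}T\} \too \mathrm{C}_r^\bullet \too 0. $$
The complex $\mathrm{C}^\bullet$ is a resolution of $\Oc(B)$, with admissible differentials by Remark \ref{Rmk:OpenMapping}. Hence $\mathrm{C}^\bullet\{r^{-1}T\}$ is a resolution of $\Oc(B)\{r^{-1}T\}$. The long exact sequence shows that $\Oc_{B_r}$ is acyclic and that $\ev$ is surjective. The same holds after any extension of scalars, so $\ev$ is admissible by Remark \ref{Rmk:OpenMapping}.
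\end{proof}

\begin{remark} \label{Rmk:Basis} On a compact holomorphically separable space $B$, the topology is the coarsest one making the functions $|h|$, $h \in \Oc(B)$, continuous. Rational domains of a Liu space are Liu spaces \cite[Proposition 3.9]{MP}. So each point of a locally Stein space has a basis of neighbourhoods made of Liu domains.
\end{remark}

\section{The local maximum principle} \label{sec:Maximum}

In this section $X$ is a $k$-analytic space and $L$ is a compact subset of $X$.

\subsection{Localization of peaks}

\begin{lemma} \label{lem:Powers} Let $P$ be a compact space and $u, v \colon P \to \R_{\ge 0}$, with $u$ upper semicontinuous and $v$ continuous. Set $Q = \Max_P(u)$, and suppose that $a = \sup_P u$ and $b = \sup_Q v$ are positive. If $W$ is an open subset containing $\Max_Q(v)$, then $\Max_P(u^n v) \subset W$ for all large $n$.
\end{lemma}

\begin{proof} The maximum of $u^n v$ is at least $a^n b$, so it is attained only where $v \ge b$. The compact set $\{ v \ge b \} \smallsetminus W$ does not meet $Q$. Hence $u \le \theta a$ on it for some $\theta < 1$, and $u^n v < a^n b$ on it for large $n$.
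\end{proof}

\begin{lemma} \label{lem:Localization} Let $(B, f)$ be a peak of $L$ with $B$ holomorphically separable. Let $\mathcal{W}$ be a family of open subsets covering $\Max_{L \cap B} |f|$. Then there are $W \in \mathcal{W}$ and $g \in \Oc(B)$ such that $\|g\|_{L \cap B} > 0$ and $\Max_{L \cap B} |g| \subset W$.
\end{lemma}

\begin{proof} Set $Q_0 = L \cap B$, $h_1 = f$ and $Q_1 = \Max_{Q_0} |f|$. By Remark \ref{Rmk:Basis} and compactness, there are $h_2, \dots, h_m \in \Oc(B)$ such that each subset of $Q_1$ on which all the $|h_i|$ are constant lies in a member of $\mathcal{W}$. Define inductively $Q_i = \Max_{Q_{i-1}} |h_i|$. Then $Q_m$ lies in some $W \in \mathcal{W}$.

If $h_i$ vanishes on $Q_{i-1}$, replace it by $1$; this does not change $Q_i$. Start from $g_m = 1$ and set $g_{i-1} = h_i^{n_i} g_i$, with $n_i$ large. By Lemma \ref{lem:Powers} and descending induction, $\|g_i\|_{Q_i} > 0$ and $\Max_{Q_i} |g_i| \subset W$ for all $i$. Take $g = g_0$.
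\end{proof}

\begin{corollary} \label{cor:Peaks} \
\begin{enumerate}
\item If $L$ has a peak $(B, f)$ with $B$ holomorphically separable, then $\Gamma(L) \neq \emptyset$.
\item Suppose $X$ locally Stein (resp. good). Then each neighbourhood of a point of $\Gamma(L)$ contains a Liu (resp. affinoid) domain carrying a peak of $L$.
\end{enumerate}
\end{corollary}

\begin{proof} Let $(B,f)$ be as in (1). The set $Q = \Max_{L \cap B}|f|$ lies in $\inte B$. Choose for each $y \in Q$ a compact analytic domain $B_y \subset B$ which is a neighbourhood of $y$. Lemma \ref{lem:Localization}, applied to the sets $\inte B_y$, gives a peak of the form $(B_y, g)$.

If $\Gamma(L)$ were empty, the $B_y$ could be chosen to carry no peak. This proves (1). For (2), start from a peak contained in a small Liu neighbourhood of the given point, and take the $B_y$ to be Liu (resp. affinoid) domains.
\end{proof}

\subsection{Plurisubharmonic functions}

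\begin{lemma} \label{lem:MaxPsh} Let $\phi$ be a psh function on an open subset $U$ of $X$. If the set $Q = \Max_{L \cap U}(\phi)$ is compact, then $\Gamma(Q) \subset \Gamma(L)$.
\end{lemma}

\begin{proof} If $\phi = -\infty$ on $L \cap U$, then $Q = L \cap U$ and the statement is clear. Otherwise, let $(B, f)$ be a peak of $Q$, with $B \subset U$ so small that $\phi$ is on $B$ the limit of a decreasing net of Fubini--Study functions $\phi_j$. It suffices to show that $B$ carries a peak of $L$.

Lemma \ref{lem:Powers}, with $P = L \cap B$, $u = e^\phi$, $v = |f|$ and $W = L \cap \inte B$, gives $n \ge 1$ such that
$$ \sup_{L \cap \partial B} e^{n \phi} |f| < \sup_{L \cap B} e^{n \phi}|f|. $$
The supremum over a compact set commutes with decreasing limits of continuous functions. So the same inequality holds for some $\phi_j = \frac{1}{m} \max_i (\log|f_i| + c_i)$. Choose $i$ such that $e^{n c_i} \|f_i^n f^m\|_{L \cap B}$ is largest. Then $(B, f_i^n f^m)$ is a peak of $L$.
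\end{proof}

\begin{proposition} \label{prop:LocalMaximumSets} Suppose that $X$ is locally Stein and $L$ is a local maximum set. Then:
\begin{enumerate}
\item $L$ does not lie in the interior of a Liu domain, and in particular it is not a point;
\item $L$ contains a local maximum set on which all psh functions on $X$ are constant;
\item a function which is constant on $L$ is strictly psh at no point of $L$.
\end{enumerate}
\end{proposition}

\begin{proof} (1) If $L \subset \inte B$, then $(B, 1)$ is a peak of $L$. This contradicts Corollary \ref{cor:Peaks} (1).

(2) Let $(L_i)$ be a chain of local maximum sets and $L'$ its intersection, which is non-empty. If $\Gamma(L') \neq \emptyset$, then $L'$ has a peak $(B, f)$ with $B$ a Liu domain. As $\|f\|_{L_i \cap \partial B}$ decreases to $\|f\|_{L' \cap \partial B}$, it is a peak of some $L_i$, contradicting Corollary \ref{cor:Peaks} (1). By Zorn's lemma, $L$ thus contains a minimal local maximum set. Psh functions are constant on it by Lemma \ref{lem:MaxPsh}.

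(3) Suppose the function strictly psh at $x \in L$, and let $B$, $\psi$, $\psi'$ be as in Definition \ref{def:psh}. Since $\psi + \psi'$ is constant on $L \cap B$, the set $Q = \Max_{L \cap B}(\psi')$ is the set where $\psi$ attains its minimum on $L \cap B$. It therefore lies in $\inte B$. By Lemma \ref{lem:MaxPsh} it is a local maximum set, contradicting (1).
\end{proof}

\section{Attaching caps} \label{sec:Caps}

\subsection{Cuts}

\begin{definition} Let $L$ be a compact subset of a $k$-analytic space $X$. A \emph{cut} of $L$ is a triple $c = (B, f, r)$ made of a compact analytic domain $B$ of $X$, called the \emph{cap}, a function $f \in \Oc(B)$ and a real number $r > \|f\|_{L \cap \partial B}$. The set \emph{obtained from $L$ by the cut $c$} is
$$ L^c = L \smallsetminus \{ x \in B : |f(x)| > r \}. $$
\end{definition}

The points removed lie in $\inte B$, so $L^c$ is compact. We will use two further properties.
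\begin{enumerate}[(C1)]
\item If $L' \subset L$ is compact, then $c$ is a cut of $L'$ and $(L')^c = L' \cap L^c$. Hence a sequence of cuts turning $L$ into $E$ turns $L'$ into $L' \cap E$.
\item If $L$ is an analytic domain, then $(B \cap L, f, r)$ is a cut of $L$ in the ambient space $L$, with the same effect as $c$. Moreover $L^c$ is an analytic domain.
\end{enumerate}
For the last assertion, choose a compact analytic domain $D$ of $L$ containing the compact set $L \smallsetminus \inte B$ and disjoint from $\{ x \in B : |f(x)| \ge r\}$. Then $L^c$ is the union of $D$ and $\{ x \in B \cap L : |f(x)| \le r\}$.

\subsection{The gluing lemma} \label{sec:Gluing}
Let $Y$ be a compact $k$-analytic space and $c = (B, f, r)$ a cut of $Y$. Fix $\rho$ with $\|f\|_{\partial B} < \rho < r$. For $s = \rho, r$ set
$$ B_s = \{ x \in B : |f(x)| \le s \}, \qquad Y_s = (Y \smallsetminus B) \cup B_s, $$
so that $Y_r = Y^c$. The covers $Y_r = Y_\rho \cup B_r$ and $Y = Y_r \cup B = Y_\rho \cup B$ have difference maps
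\begin{align*}
\delta_1 &\colon \Oc(Y_\rho) \oplus \Oc(B_r) \too \Oc(B_\rho), \\
\delta_2 &\colon \Oc(Y_r) \oplus \Oc(B) \too \Oc(B_r), \\
\delta_3 &\colon \Oc(Y_\rho) \oplus \Oc(B) \too \Oc(B_\rho).
\end{align*}
As above, let $\ev \colon \Oc(B)\{r^{-1}T\} \to \Oc(B_r)$ send $T$ to $f$.

\begin{lemma} \label{lem:Gluing} \
\begin{enumerate}
\item If $\delta_1$ is admissible and $\ev$ is an admissible surjection, then $\delta_2$ is an admissible surjection.
\item If $\delta_2$ is admissible and $\ev$ is surjective, then $\Oc(Y)$ is dense in $\Oc(Y_r)$.
\item If $\delta_3$ is admissible and $b \in \Oc(B)$, there are a constant $M$ and functions $F_n \in \Oc(Y)$, for $n \ge 1$, such that
$$ \|F_n\|_{Y_\rho} \le M \rho^n, \qquad \|F_n - b f^n\|_B \le M \rho^n. $$
For $b = 1$ and $n$ large, $Y_r = \{ x \in Y : |F_n(x)| \le r^n \}$.
\end{enumerate}
\end{lemma}

\begin{proof} We use only (N1), (N2) and the fact that $\Oc$ is a sheaf.

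(1) Let $g \in \Oc(B_r)$, set $\gamma = \nu_{B_r}(g)$, and let $N \ge 1$ be an integer to be chosen. The constants $M_1, M_2, \dots$ below depend neither on $g$ nor on $N$. Write $g = \sum_{n \ge 0} b_n f^n$, with $b_n \in \Oc(B)$ such that $\nu_B(b_n) r^n$ tends to $0$ and is at most $M_1 \gamma$. Split the series as
$$ g = p + h, \qquad p = \sum_{n < N} b_n f^n \in \Oc(B), \qquad h = \sum_{n \ge N} b_n f^n \in \Oc(B_r). $$
By (N2), applied on $B_r$ and on $B_\rho$,
$$ \nu_{B_r}(h) \le M_2 \gamma, \qquad \nu_{B_\rho}(h) \le M_2 (\rho/r)^N \gamma. $$
The restriction of $h$ to $B_\rho$ is $\delta_1(0, -h)$. Since $\delta_1$ is admissible, it is also $\delta_1(u, v)$ for some $u \in \Oc(Y_\rho)$ and $v \in \Oc(B_r)$ of norm at most $M_3 (\rho/r)^N \gamma$. The functions $u$ and $h + v$ agree on $B_\rho$. They glue to a function $H \in \Oc(Y_r)$ with $\nu_{Y_r}(H) \le M_4 \gamma$, and
$$ \delta_2(H, -p) = h + v + p = g + v. $$

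Now fix $N$ with $M_3 (\rho/r)^N \le 1/2$. Then $\nu_B(p)$ is bounded by a fixed multiple of $\gamma$. So there is a constant $M$ with the following property: for each $g$, some element of norm at most $M \nu_{B_r}(g)$ has image under $\delta_2$ within $\nu_{B_r}(g)/2$ of $g$. Apply this to the error repeatedly and sum the resulting series. This gives a preimage of $g$ of norm at most $M \nu_{B_r}(g)$.

\medskip

(2) Let $a \in \Oc(Y_r)$. There are $p_j \in \Oc(B)$ tending to $a$ in $\Oc(B_r)$, which means that $\delta_2(a, p_j)$ tends to $0$. Choose $(u_j, v_j)$ tending to $0$ with $\delta_2(u_j, v_j) = \delta_2(a, p_j)$. Then $a - u_j$ and $p_j - v_j$ glue to a function on $Y$, and these functions tend to $a$ on $Y_r$.

\medskip

(3) The restriction of $b f^n$ to $B_\rho$ lies in the image of $\delta_3$ and has norm $O(\rho^n)$. Write it as $u_n - v_n$, with $u_n \in \Oc(Y_\rho)$ and $v_n \in \Oc(B)$ of norm $O(\rho^n)$. Let $F_n$ be $u_n$ on $Y_\rho$ and $b f^n + v_n$ on $B$. The last assertion holds as soon as $M \rho^n < r^n$.
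\end{proof}

\begin{proposition} \label{Prop:Cap} Let $c = (B, f, r)$ be a cut of a compact $k$-analytic space $Y$.
\begin{enumerate}
\item If $Y$ is a Liu space, then so is $Y^c$, and $\Oc(Y)$ is dense in $\Oc(Y^c)$.
\item If $B$ is a Liu space, then $\HH^1(Y, \Oc) \to \HH^1(Y^c, \Oc)$ is surjective.
\item If $B$ and $Y^c$ are Liu spaces, then so is $Y$.
\end{enumerate}
\end{proposition}

\begin{proof} (1) The map $\delta_3$ is admissible by Lemma \ref{lem:Cousin}. By Lemma \ref{lem:Gluing} (3), $Y^c$ is defined in $Y$ by an inequality $|F| \le r^n$. Apply Lemma \ref{lem:Weierstrass}.

(2) By Lemma \ref{lem:Weierstrass}, $\HH^1(B_r, \Oc) = 0$. Apply the Mayer--Vietoris sequence to $Y = Y_r \cup B$.

(3) The map $\delta_1$ is admissible by Lemma \ref{lem:Cousin}, and $\ev$ is an admissible surjection by Lemma \ref{lem:Weierstrass}. So $\delta_2$ is surjective by Lemma \ref{lem:Gluing} (1). Since $\Oc$ is acyclic on $Y_r$, $B$ and $B_r$, the Mayer--Vietoris sequence shows that $\Oc_Y$ is acyclic. A cut remains a cut after extending scalars, and we have only used that $\Oc_B$ and $\Oc_{Y_r}$ are universally acyclic. Hence $\Oc_Y$ is universally acyclic.

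By Lemma \ref{lem:Cousin}, parts (2) and (3) of Lemma \ref{lem:Gluing} now apply. Let $x \neq y$ be points of $Y$. If both lie in $Y_r$, a function on $Y$ separates them because $\Oc(Y)$ is dense in $\Oc(Y_r)$. If exactly one does, a function $F_n$ defining $Y_r$ separates them.

Suppose finally that both lie in $B \smallsetminus B_r$. Take $b = 1$ if $|f(x)| \neq |f(y)|$, and otherwise take $b \in \Oc(B)$ with $|b(x)| \neq |b(y)|$. Up to exchanging the points, $|bf^n(x)| > |bf^n(y)|$ for all $n \ge 1$. As $|f(x)| > \rho$, we also have $|bf^n(x)| > M \rho^n$ for large $n$. Then $|F_n(x)| > |F_n(y)|$. Thus $Y$ is holomorphically separable.
\end{proof}

\subsection{Decomposition into caps}

\begin{lemma} \label{lem:Peeling} Let $X$ be a locally Stein $k$-analytic space and $K \subset N$ compact subsets. Let $U$ be an open neighbourhood of $K^\natural$ and $N'$ a neighbourhood of $N$. There is a finite sequence of cuts, whose caps are Liu domains contained in $N'$, turning $N$ into a set $E$ with $K \subset E \subset U$.
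\end{lemma}

\begin{proof} Let $\mathcal{E}$ be the family of the sets which contain $K$ and are obtained from $N$ by such a sequence of cuts. It contains $N$, and it is stable under finite intersections by (C1). Let $L$ be the intersection of all its members. By compactness it suffices to show $L \subset U$, hence to show $\Gamma(L) \subset K$.

Suppose that $\Gamma(L)$ has a point outside $K$. By Corollary \ref{cor:Peaks} (2), $L$ has a peak $(B, f)$, where $B \subset N' \smallsetminus K$ is a Liu domain. Choose $r$ with
$$ \|f\|_{L \cap \partial B} < r < \|f\|_{L \cap B}. $$
The compact set $\{ x \in \partial B : |f(x)| \ge r\}$ misses $L$, so it misses some $E \in \mathcal{E}$. Then $c = (B, f, r)$ is a cut of $E$. The set $E^c$ belongs to $\mathcal{E}$ and does not contain $L$, a contradiction.
\end{proof}

\begin{proposition} \label{Prop:Decomposition} Let $X$ be a locally Stein $k$-analytic space, countable at infinity, such that $K^\natural$ is compact for each compact $K$. There are compact analytic domains $D_0 \subset D_1 \subset \cdots$, whose interiors cover $X$, such that each $D_j$ is obtained from $D_{j+1}$ by one cut whose cap is a Liu domain of $D_{j+1}$. If $X$ contains no local maximum set, one can take $D_0 = \emptyset$.
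\end{proposition}

\begin{proof} Choose compact analytic domains $N_n$, $n \in \N$, covering $X$, with $N_0 = \emptyset$ and $N_n^\natural \subset \inte N_{n+1}$. If $X$ contains no local maximum set, then $N_0^\natural$ is empty and we take $N_1 = \emptyset$.

Lemma \ref{lem:Peeling} gives a sequence of cuts $\sigma_n$, whose caps are Liu domains contained in $N_{n+3}$, turning $N_{n+2}$ into a compact analytic domain $E_n$ with
$$ N_n \subset E_n \subset \inte N_{n+1}. $$
We have $E_n \subset E_{n+1} \subset N_{n+2}$, so $\sigma_n$ turns $E_{n+1}$ into $E_n$ by (C1).

Consider one step of this passage from $E_{n+1}$ to $E_n$, in which a cut $(B, f, r)$ is applied to a domain $D$. The domain $D$ is obtained from $N_{n+3}$ by $\sigma_{n+1}$ followed by part of $\sigma_n$. Since $B \subset N_{n+3}$, the same cuts turn $B$ into $B \cap D$. By (C2) and Proposition \ref{Prop:Cap} (1), $B \cap D$ is a Liu space. The step is therefore given by the cut $(B \cap D, f, r)$ of $D$, which is of the required kind.

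Let $(D_j)$ list the $E_n$ and the intermediate domains in increasing order, starting from $E_0 \subset N_1$. Repetitions are harmless, as they correspond to cuts with empty cap.
\end{proof}

\section{The Levi problem when a boundary is allowed} \label{sec:Levi}

\subsection{Characterization of Stein spaces}

\begin{theorem} \label{Thm:Levi} Conditions \textup{(1)--(4)} of Theorem \ref{Thm:LeviIntro} are equivalent. Moreover, if they hold and an open cover of $X$ is given, the function in \textup{(2)} can be chosen so that each neighbourhood $B$ in Definition \ref{def:psh} lies in a member of the cover.
\end{theorem}

\begin{proof} We prove $(4) \Rightarrow (1) \Rightarrow (3) \Rightarrow (4)$ and $(1) \Rightarrow (2) \Rightarrow (4)$.

\medskip

(4) $\Rightarrow$ (1) Let $(D_j)$ be given by Proposition \ref{Prop:Decomposition}, with $D_0 = \emptyset$. By induction and Proposition \ref{Prop:Cap} (3), each $D_j$ is a Liu space. By Proposition \ref{Prop:Cap} (1), $\Oc(D_{j+1})$ is dense in $\Oc(D_j)$. The $D_j$ form a G-cover because their interiors cover $X$.

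\medskip

(1) $\Rightarrow$ (3) This follows from Theorem \ref{Thm:MP}, using the functions $\log|f|$.

\medskip

(3) $\Rightarrow$ (4) By Proposition \ref{prop:LocalMaximumSets} (1) and (2), there is no local maximum set. Let $L \neq \emptyset$ be compact and $\phi$ psh on $X$. The set $Q = \Max_L(\phi)$ is compact and non-empty, so $\Gamma(Q)$ is non-empty. It lies in $Q \cap \Gamma(L)$ by Lemma \ref{lem:MaxPsh}. Hence
\begin{equation} \label{eq:MaximumPrinciple}
\sup_L \phi = \sup_{\Gamma(L)} \phi.
\end{equation}
If $\Gamma(L) \subset K$, it follows that $L$ lies in the relatively compact set attached to $K$ in (3).

\medskip

(2) $\Rightarrow$ (4) For later use we prove a little more.

\begin{claim} \label{claim:Exhaustion} Let $\phi$ be a continuous psh exhaustion function on a locally Stein space, strictly psh outside a compact subset $K_0$. Then $K^\natural$ is compact for each compact $K$, and it is empty if $K$ and $K_0$ are empty.
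\end{claim}

Indeed, let $L \neq \emptyset$ be compact with $\Gamma(L) \subset K$, and set $Q = \Max_L(\phi)$. If $\Gamma(Q) \neq \emptyset$, then $Q$ meets $K$ by Lemma \ref{lem:MaxPsh}. Otherwise $Q \subset K_0$ by Proposition \ref{prop:LocalMaximumSets} (3). In both cases $K \cup K_0$ is non-empty and $L \subset \{ \phi \le \sup_{K \cup K_0} \phi \}$. This proves the claim.

\medskip

(1) $\Rightarrow$ (2) Exhaust $X$ by compact sets $K_n \subset \inte K_{n+1}$, each equal to its holomorphically convex hull. For $y \notin K_n$ there are $f \in \Oc(X)$ and $t > 0$ with $\|f\|_{K_n} < t < |f(y)|$. A multiple of the maximum of finitely many functions $\log^+ (|f|/t)$ then vanishes on $K_n$ and is at least $n$ on $K_{n+2} \smallsetminus \inte K_{n+1}$. The sum of these functions over $n$ is locally finite. It is a continuous psh exhaustion function $\phi_0$.

Let $x \in X$, and let $B$ be a Liu neighbourhood of $x$ inside a member of the cover. By holomorphic separability and compactness of $\partial B$, there are finitely many $h_i, g_j \in \Oc(X)$ and $t_i, s_j > 0$ such that the inequalities $|h_i| \le t_i$, $|g_j| \ge s_j$ hold strictly at $x$ and have no common solution in $\partial B$. This remains true after replacing $B$ by its rational domain defined by the inequalities $|g_j| \ge s_j/2$. Set
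$$ \theta_x = \sum_i \log^+ \frac{|h_i|}{t_i} + \sum_j \log^+ \frac{|g_j|}{s_j}, \qquad \psi_x = \sum_i \log^+ \frac{|h_i|}{t_i} + \sum_j \log^+ \frac{s_j}{|g_j|}. $$
The function $\theta_x$ is Fubini--Study on $X$. The functions $\psi_x$ and $\theta_x - \psi_x = \sum_j \log (|g_j|/s_j)$ are real-valued and Fubini--Study on $B$. As $\psi_x$ vanishes near $x$ and is positive on $\partial B$, the function $\theta_x$ is strictly psh at all points of a neighbourhood of $x$.

Countably many of these neighbourhoods, attached to points $x_n$, cover $X$. Choose rational numbers $\epsilon_n > 0$ so small that $\sum \epsilon_n \theta_{x_n}$ converges uniformly on compact sets. A uniform limit of real-valued Fubini--Study functions is also a decreasing limit of such functions. Hence $\phi_0 + \sum \epsilon_n \theta_{x_n}$ has the required properties.
\end{proof}

\subsection{Morphisms to a Stein space} \label{sec:Morphisms}

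\begin{proof}[Proof of Corollary \ref{Cor:Morphisms}] If $\pi$ is topologically proper, a psh exhaustion function of $Y$ pulls back to one of $X$. In both cases of the statement, $X$ is locally Stein and countable at infinity. It suffices to show that $X$ contains no local maximum set. Indeed \eqref{eq:MaximumPrinciple} then holds, and applied to the exhaustion function it gives condition (4).

Suppose that $X$ contains a local maximum set $L$. By Proposition \ref{prop:LocalMaximumSets} (2) and holomorphic separability of $Y$, we may assume that $L$ lies in a fibre $X_y$. In case (1), $L$ is then a compact subset of a Stein open subset. So it lies in the interior of a Liu domain, contradicting Proposition \ref{prop:LocalMaximumSets} (1).

In case (2), let $B'$ be a compact analytic domain of the $\khat(y)$-analytic space $X_y$ containing $L$ in its interior, and let $V$ be an affinoid neighbourhood of $y$. The set $L$ is covered by the interiors of the affinoid domains $B$ of $X$ such that $\pi(B) \subset V$ and $B \cap X_y \subset B'$. Apply Lemma \ref{lem:Localization} in $X_y$ to the peak $(B', 1)$. We get such a domain $B$ and $g \in \Oc(B')$ with
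$$ \|g\|_{L \cap \partial B} < \|g\|_{L \cap B}, $$
where $\partial B$ is the boundary in $X$. The quotients $g'/h$, with $g' \in \Oc(B)$, $h \in \Oc(V)$ and $h(y) \neq 0$, are dense in $\Oc(B \cap X_y) = \Oc(B) \hotimes_{\Oc(V)} \khat(y)$. So the inequality holds for one of them. As $|h|$ is constant on $L$, the pair $(B, g')$ is a peak of $L$ in $X$. This contradicts Corollary \ref{cor:Peaks} (1).
\end{proof}

\section{Strong pseudoconvexity when the boundary is empty} \label{sec:OneConvex}

In this section $k$ is non-trivially valued and $X$ has no boundary. We begin with the finiteness argument of Cartan, Serre and Kiehl.

\begin{lemma} \label{lem:Schwartz} Let $D$, $D'$ be compact analytic domains of $X$ with $D \subset \inte D'$. If $\HH^1(D', \Oc) \to \HH^1(D, \Oc)$ is surjective, then $\HH^1(D, \Oc)$ is finite-dimensional.
\end{lemma}

\begin{proof} Choose a finite affinoid cover $\mathcal{U} = (U_i)$ of $D$ and a family $\mathcal{V} = (V_i)$ of affinoid domains of $D'$ with $U_i \subset \inte V_i$. As $X$ has no boundary, the maps $\Oc(V_i \cap V_j) \to \Oc(U_i \cap U_j)$ are inner \cite[Proposition 2.5.9]{Berkovich90}, hence completely continuous. The map in the statement factors through $\HH^1(\bigcup V_i, \Oc)$. So the sum of the restriction and the coboundary,
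$$ \mathrm{Z}^1(\mathcal{V}, \Oc) \oplus \mathrm{C}^0(\mathcal{U}, \Oc) \too \mathrm{Z}^1(\mathcal{U}, \Oc), $$
is surjective. By Schwartz's theorem \cite[\S 1]{KiehlFinite}, a completely continuous perturbation of a surjection has finite-dimensional cokernel. Thus the coboundary has finite-dimensional cokernel.
\end{proof}

\begin{theorem} \label{Thm:OneConvex} Suppose that $X$ has a continuous psh exhaustion function which is strictly psh outside a compact subset. Then:
\begin{enumerate}
\item $X$ is holomorphically convex;
\item there is a proper morphism $\pi \colon X \to S$ onto a Stein space without boundary which is an isomorphism over the complement of finitely many rigid points;
\item $\HH^q(X, F)$ is finite-dimensional for all coherent sheaves $F$ and all $q \ge 1$.
\end{enumerate}
\end{theorem}

\begin{proof} (1) By Claim \ref{claim:Exhaustion}, Proposition \ref{Prop:Decomposition} applies and gives domains $D_j$. By Proposition \ref{Prop:Cap} (2), the maps $\HH^1(D_{j+1}, \Oc) \to \HH^1(D_j, \Oc)$ are surjective. Each $D_j$ lies in the interior of a later one, so $\HH^1(D_j, \Oc)$ is finite-dimensional by Lemma \ref{lem:Schwartz}.

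By Lemmas \ref{lem:Cousin} and \ref{lem:Weierstrass}, parts (2) and (3) of Lemma \ref{lem:Gluing} apply to each cut. Thus $\Oc(D_{j+1})$ is dense in $\Oc(D_j)$, and $D_j$ is defined in $D_{j+1}$ by an inequality $|G_j| \le s_j$ with $G_j \in \Oc(D_{j+1})$. By the Mittag-Leffler argument, $\Oc(X)$ is dense in every $\Oc(D_j)$.

Let $x \notin D_i$. Then $x \in D_{j+1} \smallsetminus D_j$ for some $j \ge i$, and a close approximation $G \in \Oc(X)$ of $G_j$ satisfies $|G(x)| > \|G\|_{D_i}$. Hence each $D_i$ is its own holomorphically convex hull, and (1) follows.

\medskip

(2) The Remmert reduction \cite[Theorem 6.1]{MP} is a proper surjection $\pi \colon X \to S$ with connected fibres, where $S$ is Stein without boundary and $\pi_\ast \Oc_X = \Oc_S$. The union $Z$ of the fibres of positive dimension is Zariski-closed, by semicontinuity of the fibre dimension \cite{Ducros}.

Such a fibre $X_s$ is a local maximum set. Otherwise it has a peak $(B, f)$ with $B$ affinoid, by Corollary \ref{cor:Peaks} (2). On a space without boundary, $|f|$ is constant near any point where it has a local maximum (see \cite{GR}). So $\Max_{X_s \cap B} |f|$ is open and closed in $X_s$. Then $X_s \subset B$, and $X_s$ is both proper and affinoid, hence finite. This is a contradiction.

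Thus $Z \subset \emptyset^\natural$, and $Z$ is compact. Its image $T$ is a compact Zariski-closed subset of $S$. It is therefore affinoid and without boundary, that is, a finite set of rigid points. Over $S \smallsetminus T$ the morphism $\pi$ is proper with finite fibres, hence finite. It is an isomorphism there since $\pi_\ast \Oc_X = \Oc_S$.

\medskip

(3) For $q \ge 1$ the coherent sheaf $\mathrm{R}^q \pi_\ast F$ is supported on $T$. Since $S$ is Stein, $\HH^q(X, F)$ is its space of global sections.
\end{proof}

\section{Perfectoid spaces} \label{sec:Perfectoid}

\subsection{A local criterion} In this section we work with adic spaces over a perfectoid field $K$, and refer to \cite{ScholzePerfectoid} for perfectoid spaces and tilting.

\begin{theorem} \label{Thm:Perfectoid} Let $S = \Spa(R, R^+)$ be an affinoid adic space over $K$, let $X$ be a perfectoid space and let $\pi \colon X \to S$ be a morphism. Assume that:
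\begin{enumerate}[\upshape (a)]
\item for each perfectoid affinoid field $(L, L^+)$ over $K$, the map
$$ X(L, L^+) \too X(L, L^\circ) \times_{S(L, L^\circ)} S(L, L^+) $$
is bijective;
\item the closure of each point of $S$ lies in an open subset whose preimage is affinoid perfectoid.
\end{enumerate}
Then $X$ is affinoid perfectoid.
\end{theorem}

Condition (a) is the valuative criterion of properness, and (b) is a local condition on the Berkovich spectrum $\mathcal{M}(R)$. When $\pi$ is the identity, the theorem says that a sheafy Tate $K$-algebra which is perfectoid locally on its Berkovich spectrum is perfectoid.

\begin{proof} Fix $\varpi \in K$ with $0 < \rho := |\varpi| < 1$.

\emph{Reduction to two open subsets.} The retraction $S \to \mathcal{M}(R)$ onto the rank one points sends closed sets to closed sets, and its fibres are the closures of those points. So (b) gives an open cover of $\mathcal{M}(R)$ with the following property: a rational subset of $S$ whose rank one points lie in a member of the cover has affinoid perfectoid preimage.

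By Lebesgue's covering lemma, there is an open neighbourhood $\Omega$ of the diagonal of $\mathcal{M}(R)$ such that each set $E$ with $E \times E \subset \Omega$ lies in a member of the cover. Let $(x, y) \notin \Omega$. Up to exchanging $x$ and $y$, a scalar multiple $f$ of a power of a function separating them satisfies $|f(x)| < \rho$ and $|f(y)| > 1$. By compactness, finitely many functions $f_1, \dots, f_m \in R$ suffice for all such pairs.

Consider the $2^m$ rational subsets obtained by imposing, for each $i$, either $|f_i| \le 1$ or $|f_i| \ge |\varpi|$. None contains a pair outside $\Omega$, so they all have affinoid perfectoid preimage. By induction on $m$ we are reduced to the following case: there is $f \in R$ such that the open subsets $\{|f| \le 1\}$ and $\{ |f| \ge |\varpi| \}$ of $X$ are affinoid perfectoid.

\medskip

\emph{Gluing on the tilt.} Let $Y = X^\flat$. Let $Y_1$, $Y_\rho$ and $B$ be the tilts of $\{|f| \le 1\}$, $\{|f| \le |\varpi|\}$ and $\{|f| \ge |\varpi|\}$. Since $f$ is invertible on the last set, the approximation lemma \cite[Corollary 6.7]{ScholzePerfectoid} gives $g \in \Oc(B)$ with $|g^\sharp| = |f|$ at every point. The sets $B_1 = B \cap Y_1$ and $B_\rho = B \cap Y_\rho$ are then defined in $B$ by $|g| \le 1$ and $|g| \le \rho$.

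This is the configuration of \S \ref{sec:Gluing}, with $r = 1$ and $g$ in place of $f$. The supremum norms over rank one points are Banach norms satisfying (N1) and (N2), so the proof of Lemma \ref{lem:Gluing} applies. The map $\ev$ is surjective by definition of rational localization. The map $\delta_1$ is surjective because $Y_1$ is affinoid perfectoid, so that $\HH^1(Y_1, \Oc) = 0$. Both are admissible by the open mapping theorem. Setting $A^\flat = \Oc(Y)$, we get an exact sequence
\begin{equation} \label{eq:Perfectoid}
0 \too A^\flat \too \Oc(Y_1) \oplus \Oc(B) \stackrel{\delta_2}{\too} \Oc(B_1) \too 0.
\end{equation}
It follows that $\HH^1(Y, \Oc) = 0$, so $\delta_3$ is surjective, hence admissible. Lemma \ref{lem:Gluing} (3) gives $n \ge 1$ and $F \in A^\flat$ such that $F$ is topologically nilpotent on $Y_\rho$ and $F - g^n$ is topologically nilpotent on $B$. Therefore the open subsets
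$$ \{ |F| \le 1\} = Y_1, \qquad \{ |F| \ge 1 \} = \{ x \in B : |g(x)| \ge 1\} $$
of $Y$ are affinoid perfectoid.

The algebra $A^\flat$ is perfect and complete for a power-multiplicative norm, hence perfectoid. The sequence \eqref{eq:Perfectoid} stays exact after passing to convergent power series in a variable $T$. On each term, multiplication by $T - F$ does not decrease norms, by multiplicativity of the Gauss norm at each rank one point. It is thus injective with closed image, and its cokernel is the localization at $|F| \le 1$. The same holds for $1 - FT$ and $|F| \ge 1$. The snake lemma and the sheaf property give
$$ A^\flat\langle F \rangle = \Oc_Y(\{|F| \le 1\}), \qquad A^\flat\langle F^{-1} \rangle = \Oc_Y(\{|F| \ge 1\}). $$

\medskip

\emph{Untilting.} The morphism $Y \to \Spa(A^\flat, \Oc^+(Y))$ untilts to a morphism $j \colon X \to Z = \Spa(A, A^+)$, with $A$ perfectoid. By what precedes, $Z$ is the union of two rational subsets $Z_i = \Spa(A_i, A_i^+)$ such that $j^{-1}(Z_i) = \Spa(A_i, A'_i)$, for rings of integral elements $A_i^+ \subset A'_i$. The rings of functions on $Z_1 \cap Z_2$ and on its preimage then agree too, so $\Oc(X) = A$. We may replace $A^+$ by $\Oc^+(X)$, which does not change the $A_i$. Now $\pi$ factors through $j$.

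A point of $Z_i$ is given by a morphism $z \colon \Spa(L, L^+) \to Z_i$, with $L$ a perfectoid field. The homomorphism $A_i \to L$ defines an element of $X(L, L^\circ)$, compatible with the image of $z$ in $S(L, L^+)$. By (a) it extends to an element of $X(L, L^+)$. The image of the latter under $j$ is $z$, since both induce the same homomorphism $A \to L$. Hence $\Spa(A_i, A'_i) = \Spa(A_i, A_i^+)$, which forces $A'_i = A_i^+$. So $j$ is an isomorphism.
\end{proof}

\subsection{The Hodge--Tate period map} \label{sec:HT}
We use the following facts from \cite[Theorems 3.3.18 and 4.1.1]{ScholzeTorsion}, the level away from $p$ being small enough. The perfectoid space $\mathcal{X}^\ast$ is the tilde-limit of the minimal compactifications at finite level, which are projective. The map $\pi_{\HT}$ is $\Sp_{2g}(\Q_p)$-equivariant. The Lagrangian Grassmannian $\Fl$ is covered by the closed unit polydiscs of its $2^g$ standard affine charts, and these polydiscs have affinoid perfectoid preimage.

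\begin{proof}[Proof of Theorem \ref{Thm:HT}] Let $V \subset \Fl$ be an open affinoid subspace. We apply Theorem \ref{Thm:Perfectoid} to $\pi_{\HT}^{-1}(V) \to V$. By \cite[Proposition 2.4.5]{SW}, the set $\mathcal{X}^\ast(L, L^+)$ is the limit of the corresponding sets at finite level. By properness neither it nor $\Fl(L, L^+)$ depends on $L^+$, and (a) follows.

It suffices to check (b) at a rank one point $y \in V$. A suitable diagonal element of $\Sp_{2g}(\Q_p)$ acts on a standard chart as multiplication by $p^{-2}$. So $y$ has, in the Berkovich topology, an affinoid neighbourhood $W$ with affinoid perfectoid preimage. Any rational neighbourhood $W'$ of $y$ in $W$, for this topology, contains the closure of $y$ in the adic space. It is therefore enough to find one such that $V \cap W'$ is rational in $W'$.

Let $t_1, \dots, t_n$ be power-bounded affinoid generators of $\Oc(V \cap W)$. The local ring of $W$ at $y$ has dense image in $\khat(y)$. Hence, for $W'$ small enough, there are $g_i \in \Oc(W')$ with $\|g_i - t_i\|_{V \cap W'} < 1$. Consider the two homomorphisms
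$$ \Oc(W')\langle T_1, \dots, T_n \rangle \too \Oc(V \cap W') $$
sending $T_i$ to $t_i$ and to $g_i$. They have the same reduction, and the first is surjective. A homomorphism of affinoid algebras is finite if and only if its reduction is finite \cite[6.3.5, Theorem 1]{BGR}, so the second is finite. The inclusion of $V \cap W'$ in $\{ x \in W' : |g_i(x)| \le 1 \textup{ for all } i\}$ is thus a finite open immersion. Its image is a union of connected components, hence is rational in $W'$.
\end{proof}

\appendix

\section{Two examples} \label{sec:Examples}

Suppose $k$ non-trivially valued. Fix $q \in k$ with $0 < |q| < 1$, and let $E = \Gm^{\an}/q^\Z$ be the Tate curve.

\begin{example} \label{ex:Toroidal} \emph{Local maximum sets cannot be replaced by proper subspaces.} The following is the analogue of a classical example of Grauert. Let $\lambda \in k$ have absolute value $1$ and not be a root of unity. Let $X$ be the quotient of $(\Gm^{\an})^2$ by the automorphism $(z, w) \mapsto (qz, \lambda w)$. The function $\max(\log|w|, \log|w^{-1}|)$ is a psh exhaustion function of $X$.

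The space $X$ is the $\Gm$-torsor attached to a non-torsion line bundle on $E$. A proper curve in $X$ would give a finite cover of $E$ trivializing this line bundle, which would then be torsion. So $X$ has no proper subspace of positive dimension. On the other hand, Laurent expansions show that $\Oc(X) = k$, so $X$ is not Stein. By \eqref{eq:MaximumPrinciple} and Theorem \ref{Thm:Levi}, it contains a local maximum set.
\end{example}

\begin{example} \label{ex:NotAffinoid} \emph{Liu spaces cannot be replaced by affinoid spaces.} Let $Y$ be the complement in $E$ of the image of the disc $\{ |z - 1| < |q| \}$. It is affinoid \cite{FM}, and its preimage $Y'$ in $\Gm^\an$ contains the skeleton $\Sigma \simeq \R$ of $\Gm^\an$ in its interior. Let $T = \{ |w_1| = |w_2| = 1\}$, and let $\sigma$ be the automorphism $(w_1, w_2) \mapsto (w_1^2 w_2, w_1 w_2)$ of $T$. The quotient $X$ of $Y' \times T$ by $(q, \sigma)$ is a locally trivial bundle over $Y$ with fibre $T$. It is good and compact, and it is a Liu space by Corollary \ref{Cor:Morphisms} (2). We show that it is not affinoid.

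Let $F \in \Oc(X)$ with $\|F\|_X \le 1$. Write its pull-back as $\sum_{m \in \Z^2} a_m w^m$, where $a_m \in \Oc(Y')$, $|a_m| \le 1$, and $a_m \to 0$ uniformly on compact sets as $m \to \infty$. Translation by $q$ permutes the $a_m$ according to the action of $\sigma$ on $\Z^2$, whose non-zero orbits are infinite. So $a_0$ descends to $Y$ and, for $m \neq 0$, the function $|a_m|$ tends to $0$ at both ends of $\Sigma$. The subset of $\Sigma$ where $|a_m| = 1$ is closed, and it is open by the maximum principle. For $m \neq 0$ it is therefore empty.

Let $y \in \Sigma$, and let $x \in X$ be the image of the Gauss point of the fibre over $y$. Then $|F(x) - a_0(y)| < 1$. As $y$ maps to an inner point of the affinoid space $Y$, the reduction of $a_0(y)$ is algebraic over the residue field of $k$. So the same holds for $F(x)$, whatever $F$ is. If $X$ were affinoid it would be strictly affinoid, and $x$ would be an inner point of $X$ by \cite[Proposition 2.5.2]{Berkovich90}. It would then be an inner point of its fibre, which the Gauss point of $T$ is not.
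\end{example}

\end{document}
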